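# Almost Global Solutions of the Surface Quasi-Geostrophic Front Equation for Non-Localized Data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study surface quasi-geostrophic (SQG) fronts on the real line whose initial data are small in an unweighted Sobolev space. The front equation is cubic, quasilinear and focusing, so no uniform dispersive decay is expected for such data. We prove that, for every $M$, sufficiently smooth data of size $\varepsilon$ give solutions that remain of size $\varepsilon$ for a time $\varepsilon^{-M}$, and that their Fourier spectrum is conserved to leading order. The time scale conjectured for general focusing cubic flows is $\varepsilon^{-8}$.

**Contents.** 1. Introduction. 2. Preliminaries. 3. Reformulation of the equation. 4. Local well-posedness and energy estimate. 5. Almost global solution for small initial data. 6. Flux estimate. 7. Convex hull estimate. 8. Interaction Morawetz estimate.

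## 1. Introduction

This paper concerns the long-time behavior of small solutions of the initial value problem

$$
\begin{aligned}
&\varphi_t+\int_{\mathbb R}[\varphi_x(x)-\varphi_x(x+\zeta)]\Big\{\frac1{|\zeta|}-\frac1{\sqrt{\zeta^2+[\varphi(x)-\varphi(x+\zeta)]^2}}\Big\}\,d\zeta=2L\varphi_x,\\
&\varphi(x,0)=\varphi_0(x),
\end{aligned}\tag{1.1}
$$

where $\varphi$ is real, $x\in\mathbb R$, and $L=\log|\partial_x|$. We show that smooth data of size $\varepsilon$, with no assumption of spatial localization, give solutions that stay of size $\varepsilon$ for longer than any prescribed power of $1/\varepsilon$. The precise statement is Theorem 5.1.

The problem comes from the SQG equation $\theta_t+\mathbf u\cdot\nabla\theta=0$, $\mathbf u=\nabla^\perp(-\Delta)^{-1/2}\theta$, which models the transport of temperature along the boundary of a rotating stratified fluid [24]. Suppose that $\theta$ is constant on each side of a graph $y=\varphi(x,t)$ and jumps by $2\pi$ across it. Then the graph moves according to (1.1) [17, 18]. Local existence is due to Rodrigo [26] for smooth periodic fronts and to Gancedo [11] for patches in Sobolev spaces.

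Hunter, Shu and Zhang [19] proved that (1.1) has a global solution when $\|\varphi_0\|_{H^{1200}}+\|x\partial_x\varphi_0\|_{H^1}$ is small. Their work followed that of Córdoba, Gómez-Serrano and Ionescu [9] on more singular fronts. Ai and Avadanei [1, 2, 3] lowered the regularity to $H^{3+}$ and treated the generalized SQG family. All of these global results require a small weighted norm, which produces $t^{-1/2}$ decay. Without the weight, the energy estimates in these papers give a lifespan of order $\varepsilon^{-2}$. For extended lifespans of generalized SQG patches, see [5].

The weight has a dynamical role. A formal expansion of a wave train $\varphi\approx Ae^{i(kx+2kt\log k)}+\text{c.c.}$ (cf. [17]) gives, in a moving frame,

$$iA_t=k^{-1}A_{xx}+2(\log2)k^3|A|^2A.$$

This equation is focusing. Its solitons correspond to fronts that are arbitrarily small in every $H^s$, and it is the weight that excludes them.

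Ifrim and Tataru began a systematic study of one-dimensional cubic flows with non-localized data [20, 21, 22, 23]. They conjectured global existence in the defocusing case, and a lifespan $\varepsilon^{-8}$ for conservative flows of either sign. They proved both conjectures for semilinear and quasilinear Schrödinger equations with a phase rotation symmetry, and they expect $\varepsilon^{-8}$ to be sharp for generic focusing flows [21]. For quasilinear Klein–Gordon equations on the line, the lifespan $\varepsilon^{-4}$ is obtained in [15].

Equation (1.1) has no phase symmetry, and its known conserved quantities control no positive number of derivatives. Nevertheless, its solutions pass the $\varepsilon^{-8}$ threshold by an arbitrary power. Lifespans of this length are familiar on compact domains, where they come from nonresonance conditions on discrete frequencies [4, 6]. No such conditions are available on the line. We do not prove global existence for all small non-localized data, which remains open.

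The proof combines an energy estimate with a bound on the transfer of $L^2$ mass between frequencies. Waves with different group velocities cross once, so their interaction is integrable in time. This is expressed by interaction Morawetz estimates [8, 25], which are localized in frequency in [20, 21]. The obstruction is a soliton located where a frequency cutoff varies, because its self-interaction is not integrable in time.

We remove this obstruction by using two conservation laws. Interactions within a narrow band conserve the momentum $\int|\hat\varphi|^2$. After a normal form removes the harmonics, they also conserve the action $\int|\hat\varphi|^2/|\xi|$. They therefore do not change $\int\Gamma(\xi)|\hat\varphi|^2/\xi$ if $\Gamma$ is affine across the band. We allow $\Gamma$ to bend only at *good* frequencies, around which the mass is small at every scale.

The main difficulty is that the good frequencies move with the solution. We locate them as the contact set of a convex hull formed from the twice-integrated spectrum. The time derivative of this hull depends only on the fluxes at its contact points. Cutoffs built from the hull therefore follow the solitons, at a cost that is again a sum of transversal interactions. The resulting estimate bounds one family of interactions by $\varepsilon^{1/2}$ times a larger family, and finitely many iterations gain any power of $\varepsilon$. The use of a contact set is borrowed from the Alexandrov–Bakelman–Pucci method [7], and the hull is a one-dimensional partial balayage [14]. Functionals that count crossing waves go back to Glimm [12], and Morawetz functionals adapted to clusters go back to Graf [13].

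Two features of (1.1) need separate arguments. The group velocity is unbounded at low frequencies, where we use a one-sided commutator estimate. At high frequencies the standard energy estimate loses a logarithmic derivative [17]. We absorb this loss by local smoothing, using a multiplier of Doi's type [10] built from the solution.

Section 2 contains the weighted linear estimates, Section 3 the normal form, and Section 4 the energy estimate. In Section 5 we state the main theorem and reduce it to two lemmas, which are proved in Sections 6–8.

## 2. Preliminaries

### 2.1. Notation and parameters

Let $D=-i\partial_x$, $\langle x\rangle=(1+|x|^2)^{1/2}$, and $\omega(\xi)=2\xi\log|\xi|$, so that $2L\partial_x=i\omega(D)$. The Fourier transform is unitary. We fix a smooth even function $0\le\psi\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. The norm $\|m\|_{BV}$ is the supremum of $|m|$ plus the total variation of $m$.

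Given $M\in\mathbb N$, we set

$$
T=\varepsilon^{-M},\quad R=\varepsilon^{-2M-20},\quad n_*=4M+42,\quad N=\varepsilon^{-\kappa},\quad \gamma=\frac{\kappa}{2M+20},\quad s=4\sigma .\tag{2.1}
$$

Thus $R^\gamma=N$. A *constant* is a number that is independent of $\varepsilon$, of time, and of the solution. It may depend on $M,\kappa,\sigma$ and on constants chosen earlier. We write $X\lesssim Y$ if $X\le CY$ for a constant $C$. We write

$$X\lessapprox Y\quad\text{if}\quad X\lesssim N^pY\ \text{ with $p$ depending only on } M.$$

Only finitely many exponents $p$ occur. We choose $\kappa\le1/100$ so that $p\kappa\le1/100$ for all of them. We then take an integer $\sigma\ge\sigma_0=40(M+10)/\kappa$, and finally take $\varepsilon$ sufficiently small.

### 2.2. Weighted estimates

In the rest of this section, constants depend only on $\gamma$. Define

$$K(x)=\langle x\rangle^{\gamma-1},\qquad K_R(x)=K(x)\langle x/R\rangle^{-1},\qquad a(x)=\int_0^xK_R .$$

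Then

$$|a|\lesssim N,\qquad \langle x\rangle^{-2}\le K_R\le K,\qquad K-K_R\lesssim R^{\gamma-1}.\tag{2.2}$$

A *weight* is a function $\varpi=K*\rho$, where $\rho$ is a finite positive measure. We write $\|f\|_\varpi^2=\int\varpi|f|^2$, and define $\|f\|_{1/\varpi}$ similarly. The average of $K$ over any interval containing $x$ is $\lesssim K(x)$, and every weight inherits this property. Consequently, for $\lambda>0$ and $|b'|\le\varpi$,

$$
\varpi(x+h)\lesssim\langle h\rangle^{1-\gamma}\varpi(x),\qquad
\int\frac{\lambda\,\varpi(x+h)}{\langle\lambda h\rangle^{2}}\,dh\lesssim\varpi(x),\qquad
|b(x+h)-b(x)|\lesssim|h|\varpi(x).\tag{2.3}
$$

**Lemma 2.1.** *Let $\varpi$ be a weight.*

*(i) $\|m(D)f\|_\varpi\lesssim\|m\|_{BV}\|f\|_\varpi$.*

*(ii) If $|b'|\le\varpi$, the function $m$ is supported in an interval of length $\lambda$, and $|m''|\le\lambda^{-2}$, then $\|[b,m(D)]f\|_{1/\varpi}\lesssim\lambda^{-1}\|f\|_\varpi$.*

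*Proof.* The averaging property says that $\varpi$ is a Muckenhoupt $A_1$ weight. Hence the Hilbert transform is bounded on $L^2(\varpi)$ [16]. Part (i) follows because $m$ is a constant plus a superposition of indicators of half-lines.

For (ii), let $\check m$ be the kernel of $m(D)$. By (2.3) and Cauchy–Schwarz,

$$|[b,m(D)]f(x)|^2\lesssim\varpi(x)^2\int h^2\langle\lambda h\rangle^2|\check m(h)|^2dh\int\frac{|f(x-h)|^2}{\langle\lambda h\rangle^2}dh .$$

The first integral is $O(\lambda^{-1})$ by Plancherel's theorem. Divide by $\varpi(x)$, integrate, and use (2.3). ∎

### 2.3. The linear flux

Define

$$E_y(f)=\int K(x-y)|f|^2dx,\qquad P_y(f)=2\operatorname{Re}\int a(x-y)\,\bar f\;2Lf_x\,dx .$$

Thus $P_y$ is the derivative of $\int a(x-y)|f|^2dx$ along the linear flow.

**Lemma 2.2.** *The following hold up to errors $O(R^{-1/2}\|f\|_{L^2}^2)$.*

*(i) If $\hat f$ is supported in $[\xi_0-\lambda,\xi_0+\lambda]$, with $\lambda\le\xi_0/4$ and $R^{-1}\le\xi_0\le R$, then*
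$$P_y(f)=\big(-\omega'(\xi_0)+O(\lambda/\xi_0)\big)E_y(f).$$

*(ii) If $f$ is real and $\hat f$ is supported in $[-k,k]$, with $R^{-1}\le k\le2$, then*
$$(-2\log k-C)E_y(f)\le P_y(f)\le C(\log R)E_y(f).$$

*Proof.* Take $y=0$. We have $P_0(f)=\langle i[a,\omega(D)]f,f\rangle$ and $i[a,D]=-K_R$. For (i), subtract from $\omega$ its tangent line at $\xi_0$. Cut off the remainder at scale $\lambda$ and apply Lemma 2.1(ii) and (2.2).

For (ii), put $j(h)=(1-\psi(kh))/|h|$. Convolution with $j$ has symbol $-2\log|\xi/k|+m_0(\xi/k)$, where $m_0$ is a fixed smooth function. This symbol is bounded for $|\xi|\ge k$, so it is bounded below everywhere. We have

$$2L=2\log k+m_0(D/k)-j*{}.$$

The first term contributes $-2\log k\int K_Rf^2$ to $P_0$. The second contributes $O(E_0(f))$, by Lemma 2.1(ii). The third contributes

$$\iint\frac{a(x)-a(z)}{x-z}\,\tilde j(x-z)f(x)f(z)\,dx\,dz,\qquad \tilde j(h)=-hj'(h).\tag{2.4}$$

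Here $|\tilde j(h)|\lesssim\langle h\rangle^{-1}$. Since $\|\tilde j-j\|_{L^1}\lesssim1$, the symbol of convolution with $\tilde j$ is also bounded below.

The difference quotient in (2.4) is $O(\sqrt{K(x)K(z)})$ by (2.3), and it is also $O(N/|x-z|)$. Using the first bound for $|x-z|\le R$ and the second elsewhere proves the upper estimate.

For the lower estimate, replace $a$ by $\int_0^xK$. This changes the quotient by $O(\max(R,|x-z|)^{\gamma-1})$, which gives an allowed error. The new quotient has the form

$$\sqrt{K(x)K(z)}\,(1+e(x,z)),\qquad |e|\lesssim\frac{|x-z|}{\langle x\rangle+\langle z\rangle}.$$

With $g=\sqrt Kf$, the term $1$ gives $\langle\tilde j*g,g\rangle\ge-C\|g\|_{L^2}^2$. The term $e$ is $O(\|g\|_{L^2}^2)$ by Hilbert's inequality. ∎

## 3. Reformulation of the equation

### 3.1. Expansion of the equation

Let $p=(\varphi(x)-\varphi(x+\zeta))/|\zeta|$ and $F(p)=1-(1+p^2)^{-1/2}$. Then (1.1) reads

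$$\varphi_t=2L\varphi_x-\partial_x\int G(p)\,d\zeta,\qquad G(p)=\int_0^pF=\sum_{n=4,6,\dots}g_np^{n-1},\quad |g_n|\le1 .\tag{3.1}$$

For a functional $H$, write $X_H=\partial_x\nabla H$, where $\nabla$ is the $L^2$ gradient. The right side of (3.1) is $X_{H_2}+\sum_nX_{H_n}$, with

$$H_2=\int\varphi L\varphi\,dx,\qquad H_n=-\frac{g_n}{2n}\iint|\zeta|\,p^n\,dx\,d\zeta .$$

By translation invariance, $\|\varphi\|_{L^2}$ is conserved. Since $\|p\|_{H^m}\lesssim\langle\zeta\rangle^{-1}\|\varphi\|_{H^{m+1}}$, the field $X_{H_n}$ is an $(n-1)$-linear map from $H^{m+2}$ to $H^m$ of norm at most $C_m^n$.

By a *form* of even degree $n\ge4$ we mean an expression

$$\mathcal F(f_1,\dots,f_n)=\int_{\mathbb R^n}\int_{\mathbb R}\mu(h)\prod_jf_j(x+h_j)\,dx\,dh,\qquad \int\langle h\rangle^{2-\gamma}|\mu(h)|\,dh\lessapprox1,\tag{3.2}$$

where $\mu$ is real and symmetric and the symbol $\int\mu(h)e^{i\xi\cdot h}dh$ is supported in $[-2N,2N]^n$. The form depends only on the restriction of its symbol to $\Sigma_n=\{\xi_1+\dots+\xi_n=0\}$. We identify it with the polynomial $\mathcal F(f,\dots,f)$. The algebra property of $H^\sigma$ gives

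$$\|X_{\mathcal F}(f)\|_{H^\sigma}\lessapprox\|f\|_{H^\sigma}^{n-1}.\tag{3.3}$$

The bracket $\{\mathcal F,\mathcal G\}=\int\nabla\mathcal F\,\partial_x\nabla\mathcal G$ of two forms is a form. Indeed, its kernel is obtained from a tensor product of push-forwards of the two kernels, and the derivative costs a factor $N$.

The polynomial $H_n(\psi(D/N)f)$ is also a form. The integral in (3.2) for its kernel is bounded by

$$C\int|\zeta|^{1-n}\min(1,N|\zeta|)^n\langle\zeta\rangle^{2-\gamma}d\zeta\lesssim N^{n-2}.$$

### 3.2. Removal of the harmonics

Let $\theta_0>0$ be small, depending only on $n_*$. We call $\xi\in\Sigma_n$ *harmonic* if, for some $k\ge1/N$ and after a permutation,

$$\big||\xi_j|-k\big|\le\theta_0k\quad(j<n),\qquad\Big|\sum_{j<n}\operatorname{sgn}\xi_j\Big|\ge3 .$$

**Proposition 3.1.** *Let $\varphi\in C([0,T_1];H^{s+2})$ solve (1.1), and suppose that*

$$\|\varphi(t)\|_{H^\sigma}\le N\varepsilon,\qquad\|\partial_x^s\varphi(t)\|_{L^2}\le RN^{2\sigma}\qquad(0\le t\le T_1).\tag{3.4}$$

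*Then there is a real $u\in C^1([0,T_1];H^\sigma)$ such that $\|u-\varphi\|_{H^\sigma}\lessapprox\varepsilon^3$ and*

$$u_t=2Lu_x+\sum_{n=4,6,\dots,n_*}X_{\mathcal H_n}(u)+r,\qquad\|r\|_{H^\sigma}\le R^{-2}.\tag{3.5}$$

*Here $\mathcal H_n$ is a form of degree $n$ whose symbol vanishes at all harmonic points.*

*Proof.* By (3.4) and the choice of $\sigma$,

$$\|\mathbf 1_{|D|\ge N/n_*}\varphi\|_{H^{\sigma+2}}\lesssim RN^{2-\sigma}\le R^{-3},\qquad\|\varphi\|_{H^{\sigma+2}}\lessapprox\varepsilon .\tag{3.6}$$

We may therefore discard the $H_n$ with $n>n_*$ and replace those with $4\le n\le n_*$ by $H_n(\psi(D/N)\,\cdot\,)$. The error in the equation is $\lessapprox\varepsilon^{n_*}$ in $H^\sigma$.

The harmonic points lie close to the rays $k(\pm1,\dots,\pm1,-l)$ and their permutations, where $l$ is the sum of the signs and $|l|\ge3$. On $\Sigma_n$, the sum $\sum\omega(\xi_j)$ equals the homogeneous function

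$$\Omega(\xi)=2\sum\xi_j\log(|\xi_j|/|\xi|).$$

This function is smooth near the rays and equals $-2kl\log|l|\ne0$ on them. We can thus choose a smooth, even, symmetric cutoff $\Theta$ that equals $1$ at the harmonic points in $[-2N,2N]^n$ and is supported in a small conic neighborhood of the rays, within $N^{-1}\lesssim|\xi|\lesssim N$. Multiplication of symbols by $\Theta$ or by $\Theta/(i\Omega)$ then maps forms to forms.

We perform a Birkhoff step for each of $n=4,6,\dots,n_*$. Let $m$ be the current symbol of degree $n$, and let $\mathcal G$ have symbol $\Theta m/(i\Omega)$. Then $\{H_2,\mathcal G\}$ has symbol $-\Theta m$. By (3.3), the flow of $X_{\mathcal G}$ is defined up to times $\pm1$ on $H^\sigma$ balls of radius $\lessapprox\varepsilon$. It moves points by $\lessapprox\varepsilon^3$, and its derivative has norm at most $2$.

Pull back the equation by the time-one map. The pull-back of a field $X_H$ has a Taylor expansion in the flow time whose coefficients are the fields of the iterated brackets $\{\cdots\{H,\mathcal G\},\dots,\mathcal G\}$. Terms of degree less than $n$ are unchanged, and $m$ becomes $(1-\Theta)m$. We expand until the degree exceeds $n_*$. By (3.3), the remainder is $\lessapprox\varepsilon^{n_*}=\varepsilon^2R^{-2}$. ∎

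## 4. Local well-posedness and energy estimate

We use the following consequence of [1, Theorem 1.1] and the continuation criterion in [19, Theorem 4.6].

**Theorem 4.1.** *Let $m\ge5$ be an integer. For $\varphi_0\in H^m$, problem (1.1) has a unique solution in $C_tH^m$ on a time interval depending only on $\|\varphi_0\|_{H^m}$, and the solution depends continuously on the data. It can be continued in $H^m$ as long as its $H^5$ norm stays below a positive constant depending on $m$.*

The next estimate shows that a high norm grows only linearly in time, provided that the high frequencies are very small in a lower norm.

**Proposition 4.2.** *Let $\varphi\in C([0,T_2];H^{s+2})$ solve (1.1), where $T_2\le R^{1/2}$. Write $\varphi_l=\psi(D)\varphi$ and $\varphi_h=\varphi-\varphi_l$. Suppose that on $[0,T_2]$*

$$\|\varphi\|_{L^2}\le\varepsilon^{1/2},\qquad\|\varphi_h\|_{H^{2\sigma+5}}\le R^{-1}.$$

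*Then $\|\partial_x^s\varphi(t)\|_{L^2}\lesssim\|\partial_x^s\varphi(0)\|_{L^2}+1+t$.*

*Proof.* **1. The multiplier.** Define

$$\rho=\varphi^2+\sum_{j\le2\sigma+3}(\partial_x^j\varphi_h)^2,\qquad\rho_*=\langle\cdot\rangle^{-2}*\rho,\qquad\varpi_R=K_R*\rho,\qquad\varpi=K*\rho .$$

The last three functions vary by bounded factors on unit intervals. The band limitation of $\varphi_l$ and the local Sobolev inequality give

$$|\partial_x^j\varphi|^2\lesssim\rho_*\le\varpi_R\le\varpi\lesssim\varepsilon\quad(j\le2\sigma+2),\qquad\varpi\le\varpi_R+R^{-1/2}.\tag{4.1}$$

Let $b=1+C_0\,a*\rho$, where $C_0$ is a large constant. Then $1/2\le b\le2$, $b'=C_0\varpi_R$, and $|b''|\lesssim b'$.

In this proof all functions are real, and we write

$$\delta f=f(x)-f(y),\qquad \overline f=\tfrac12(f(x)+f(y)),\qquad \partial_\pm=\partial_x\pm\partial_y,\qquad F=F\Big(\frac{\delta\varphi}{x-y}\Big).$$

By (4.1),

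$$|F|+|\partial_+F|\lesssim\langle x-y\rangle^{-2}\,\overline{\rho_*},\qquad|\partial_-F|\lesssim\langle x-y\rangle^{-2}.\tag{4.2}$$

We claim that

$$b_t\le CC_0(\varpi+R^{-1/2}).\tag{4.3}$$

The terms of $\rho$ containing $\varphi_h$ contribute $O(NR^{-1})$ to $\partial_t(a*\rho)$. For the remaining term, fix $z$ and let $a_z=a(\cdot-z)$, so that $(a*\varphi^2)(z)=-\int a_z\varphi^2$. The linear part of $\frac d{dt}\int a_z\varphi^2$ is $P_z(\varphi_l)+O(NR^{-1})$. By Lemma 2.2(ii), this is at least $-C\varpi(z)-CR^{-1/2}$.

The nonlinear part is

$$-\iint\frac F{|x-y|}\big(\overline{a_z}\,\delta\varphi+\delta a_z\,\overline\varphi\big)\,\delta\varphi'\,dx\,dy .$$

Let $\Psi(q)=\int_0^q\tau F(\tau)d\tau=O(q^4)$. Then

$$\frac{F\,\delta\varphi\,\delta\varphi'}{|x-y|}=|x-y|\,\partial_+\Psi\Big(\frac{\delta\varphi}{x-y}\Big),$$

so in the first term we can move $\partial_+$ onto $\overline{a_z}$. Both terms are then bounded by

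$$C\iint\langle x-y\rangle^{-2}\,\overline{K(\cdot-z)}\ \overline{\rho_*}\,dx\,dy\lesssim\varpi(z).$$

This proves (4.3).

**2. The differentiated equation.** Let $v=\partial_x^s\varphi$. The symbol $\int\psi(\zeta)(1-e^{i\xi\zeta})|\zeta|^{-1}d\zeta$ differs from $2\log|\xi|$ by a constant and a term that decays rapidly at infinity. Hence

$$v_t=\int\frac{\psi(x-y)-F}{|x-y|}\,\delta v'\,dy-(s+1)\int\frac{\partial_+F}{|x-y|}\,\delta v\,dy+c_0v_x+e-\int\mathcal R\,d\zeta .\tag{4.4}$$

Here $c_0$ is a constant and $\|e\|_{L^2}\lesssim\|\varphi\|_{L^2}$. The term $\mathcal R$ is a linear combination of products

$$F^{(k-1)}(p)\,\partial_x^{s_1}p\cdots\partial_x^{s_k}p,\qquad k\ge2,\quad s_1\le s-1,\quad s_2,\dots,s_k\le2\sigma .$$

Set

$$\mathcal J=\sum_{j\le s}\int\varpi(\partial_x^j\varphi)^2,\qquad\mathcal K=\iint\frac{\psi(x-y)}{|x-y|}\,\overline{\varpi_R}\,(\delta v)^2 .$$

By (2.3), for $j\le s$,

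$$\iint\langle x-y\rangle^{-2}\,\overline\varpi\ \overline{(\partial_x^j\varphi)^2}\lesssim\mathcal J .\tag{4.5}$$

Multiply (4.4) by $2bv$ and integrate. In $\mathcal R$, the coefficient of $\partial_x^{s_1}p$ contains at least two factors controlled by (4.1), so it is $O(\langle\zeta\rangle^{-2}\overline\varpi)$. For $|\zeta|\le1$, the factor $\partial_x^{s_1}p$ is an average of $\pm\partial_x^{s_1+1}\varphi$. Thus the last three terms of (4.4) contribute $O(\mathcal J+\|v\|_{L^2})$.

Let $A=(\psi(x-y)-F)/|x-y|$. We have $\delta(bv)=\overline b\,\delta v+\delta b\,\overline v$ and $\delta v'=\partial_+\delta v=2\partial_-\overline v$. After symmetrization, the first term of (4.4) therefore contributes

$$-\frac12\iint\partial_+(A\overline b)\,(\delta v)^2-\iint\partial_-(A\,\delta b)\,\overline v^{\,2}.$$

By (4.2) and (4.5), the first of these is at most $(C_1-C_0/2)\mathcal K+C\mathcal J$, where $C_1$ is independent of $C_0$.

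For the second, write $A\,\delta b=\operatorname{sgn}(x-y)(\psi-F)q$, where $q=\delta b/(x-y)$ satisfies $|q|+|\nabla q|\lesssim\overline\varpi$. Its derivative is a measure on the diagonal with density $O(\varpi)$, plus a function of size $O(\langle x-y\rangle^{-2}\overline\varpi)$. The contribution is $O(\mathcal J)$.

The second term of (4.4) contributes

$$-(s+1)\iint\frac{\partial_+F}{|x-y|}\big(\overline b(\delta v)^2+\delta b\,\overline v\,\delta v\big)\le C_1\mathcal K+C\mathcal J .$$

Choose $C_0=4C_1+2$. Together with (4.3), these bounds give

$$\frac d{dt}\int bv^2\le-\mathcal K+C\mathcal J+CR^{-1/2}\|v\|_{L^2}^2+C\|v\|_{L^2}.\tag{4.6}$$

**3. Absorption of $\mathcal J$.** Let $\eta>0$. Since $1/|\zeta|$ is not integrable at $0$, there is a smooth probability density $k$ supported in $[-1,1]$ with $\int|\zeta|k^2\le\eta$. By Cauchy–Schwarz,

$$|v-k*v|^2(x)\le\eta\int_{|x-y|\le1}\frac{(\delta v)^2}{|x-y|}\,dy .$$

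Also $\|k*v\|_{L^2}\le C_\eta\|\varphi\|_{L^2}$. Interpolating on unit intervals for the lower derivatives and using (4.1), we get

$$\mathcal J\le C\eta\mathcal K+C_\eta+CR^{-1/2}\|v\|_{L^2}^2 .$$

Take $\eta$ small, insert this bound in (4.6), and apply Gronwall's inequality. ∎

## 5. Almost global solution for small initial data

Our main result is the following.

**Theorem 5.1.** *For every $M\in\mathbb N$ there is $\sigma_0$ such that, for each integer $\sigma\ge\sigma_0$, there are $\varepsilon_0,C>0$ with the following property. If $0<\varepsilon\le\varepsilon_0$ and $\varphi_0\in H^{4\sigma}(\mathbb R)$ satisfies*

$$\|\varphi_0\|_{H^\sigma}\le\varepsilon,\qquad\|\varphi_0\|_{H^{4\sigma}}\le\varepsilon^{-M},$$

*then (1.1) has a unique solution $\varphi\in C([-\varepsilon^{-M},\varepsilon^{-M}];H^{4\sigma})$, and*

$$\|\varphi(t)\|_{H^\sigma}\le C\varepsilon\qquad\text{for }|t|\le\varepsilon^{-M}.\tag{5.1}$$

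*Moreover, for every $\phi\in C_c^\infty(0,\infty)$ and $|t|\le\varepsilon^{-M}$,*

$$\Big|\int\phi(\xi)\big(|\hat\varphi(\xi,t)|^2-|\hat\varphi_0(\xi)|^2\big)d\xi\Big|\le C_\phi\,\varepsilon^{5/2}.\tag{5.2}$$

In particular, if $\varphi_0=\varepsilon f$ with $f\in H^\infty(\mathbb R)$, then the lifespan grows faster than every power of $1/\varepsilon$. The proof is by a continuity argument.

**Proposition 5.2 (Bootstrap).** *Let $T_1\le T$. Suppose that $\varphi\in C([0,T_1];H^{s+2})$ is a solution with data as in Theorem 5.1 and that (3.4) holds. Then on $[0,T_1]$,*

$$\|\varphi\|_{H^\sigma}\lesssim\varepsilon,\qquad\|\partial_x^s\varphi\|_{L^2}\lesssim TN^{2\sigma}.$$

From now on we assume the hypotheses of this proposition, and $u$ denotes the function in Proposition 3.1. For an interval $I\subset[0,\infty)$, let

$$u_I=\mathbf 1_I(D)u,\qquad c(\xi)=\langle\xi\rangle^{-\sigma},\qquad c_I=c(\inf I).$$

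We measure the interaction of two intervals by

$$\mathcal B(f,g)=\iint K(x-y)|f(x)|^2|g(y)|^2dx\,dy,\qquad\beta(I,I')=\frac{\mathcal B(u_I,u_{I'})}{c_I^2c_{I'}^2}.$$

For intervals of bounded length, Lemma 2.1(i) shows that $\beta$ is monotone under inclusion, up to a constant. It is also subadditive, up to a constant, under splitting into a bounded number of pieces.

Let $\nu\ge4$ be a power of $2$. A frequency $\xi_0\ge1/\nu$ is *$\nu$-good* at time $t$ if

$$\int_{|\xi-\xi_0|\le\varrho}|\hat u(\xi,t)|^2d\xi\le\nu\varepsilon\,c(\xi_0)^2\varrho\qquad\text{for all }0<\varrho\le1 .\tag{5.3}$$

Consider pairs of dyadic intervals $I,I'\subset[0,\nu N]$ of equal length, with $I$ to the left of $I'$ and $\operatorname{dist}(I,I')\ge|I|$.

- The pair is *coarse* if $|I|=\nu^{-3}$.
- It is *fine at time $t$* if $|I|<\nu^{-3}$ and both intervals lie in $[\xi_0-\nu|I|,\xi_0+\nu|I|]$ for some $\nu$-good $\xi_0$.

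Define

$$\mathcal D_\nu(t)=\sum_{\text{coarse or fine}}|I|\,\beta(I,I').$$

Since $K\le1$, the pairs of length $\lambda$ contribute $\lessapprox\lambda\varepsilon^4$. In particular,

$$\mathcal D_\nu(t)\lessapprox\varepsilon^4 .\tag{5.4}$$

The central fact is that the integral of $\mathcal D_\nu$ over the whole time interval satisfies the same bound.

**Lemma 5.3 (Interaction Morawetz estimate).** *For every constant $\nu$, we have $\int_0^{T_1}\mathcal D_\nu\,dt\lessapprox\varepsilon^4$.*

**Lemma 5.4 (Conservation of the spectrum).** *Let $\delta>0$ be a constant and let $0\le k\le N$ be an integer. If $\phi\in C^2$ is supported in $[k-\frac12,k+\frac32]\cap[\delta,\infty)$, then for $t\le T_1$,*

$$\Big|\int\phi\,\big(|\hat u(t)|^2-|\hat u(0)|^2\big)d\xi\Big|\lessapprox\varepsilon^3c(k)^2\|\phi\|_{C^2}.$$

*Proof of Proposition 5.2.* Sum Lemma 5.4 over $1\le k\le N$, using bump functions equal to $1$ on $[k,k+1]$. This bounds the $H^\sigma$ norm of the frequencies $1\le|\xi|\le N$ by $C\varepsilon$. Lower frequencies are controlled by $L^2$ conservation, and higher ones by (3.6). This proves the first estimate.

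For the second, let $N_0=N^{1/2}$. After a time-dependent translation in $x$, the function $\tilde\varphi(x,t)=N_0\varphi(x/N_0,t/N_0)$ solves (1.1) on $[0,N_0T_1]$. By (3.4),

$$\|\tilde\varphi\|_{L^2}\le\varepsilon^{1/2},\qquad\|\tilde\varphi_h\|_{L^2}\lesssim N_0^{3/2-\sigma},\qquad\|\partial_x^s\tilde\varphi\|_{L^2}\le R^2 .$$

Since $2\sigma+5\le2s/3$, interpolation and the choice of $\sigma_0$ give $\|\tilde\varphi_h\|_{H^{2\sigma+5}}\le R^{-1}$. Proposition 4.2 then yields $\|\partial_x^s\tilde\varphi\|_{L^2}\lesssim N_0T$. Scaling back proves the second estimate. ∎

*Proof of Theorem 5.1.* For data in $H^{s+2}$, Proposition 5.2 strictly improves (3.4). By Theorem 4.1, the solution extends to $[0,T]$ and satisfies (5.1). Lemma 5.4 gives (5.2) when $\varepsilon$ is small in terms of $\phi$. For other $\varepsilon$, (5.2) follows from $L^2$ conservation after enlarging $C_\phi$.

For general data, approximate $\varphi_0$ by $\psi(D/j)\varphi_0$. The $H^s$ bounds are uniform in $j$, so Theorem 4.1 allows us to pass to the limit. Negative times follow from the symmetry $(x,t)\mapsto(-x,-t)$. ∎

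## 6. Flux estimate

In this section we estimate the nonlinear flux through a cutoff that bends only at good frequencies. Let $D_0=10n_*$, and let $Q_0$ be a large integer depending only on $n_*$. Fix a constant $\nu_0$ and a dyadic constant $\ell\le1$. Let $\lambda\le\ell$ be dyadic. At a fixed time, suppose that we are given the following objects.

**(a)** A closed interval $E\subset[0,\nu_0N]$ of length at most $\nu_0\lambda$ that contains a $\nu_0$-good point. We denote its $D_0\lambda$-neighborhood in $[0,\infty)$ by $\tilde E$.

**(b)** A real odd function $\Gamma$ supported in $E\cup(-E)$, with $|\Gamma'|\le1/\lambda$, that is affine on every interval in $(0,\infty)$ containing no $\nu_0$-good point. We assume that either $E\subset[Q_0\ell,\infty)$, or else $\lambda=\ell$, $E\supset[0,Q_0\ell]$, and $\Gamma$ is linear on $[0,Q_0\ell]$.

**(c)** A weight $\varpi$, a number $\mathsf b$, and a real function $b$ with Fourier support in $[-\lambda,\lambda]$ such that $|b|\le\mathsf b$ and $|b'|\le\varpi$.

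**(d)** An operator $S=S\mathbf 1_E(|D|)$ that shifts frequencies by at most $\lambda$, has norm at most $\mathsf b$ on $L^2$ and on $L^2$ with any weight, and satisfies

$$\|(S-ib\Gamma(D))f\|_{1/\varpi}\le\lambda^{-1}\|f\|_\varpi .\tag{6.1}$$

Let $d(E)$ be the sum of $\min(\lambda,|I|)\beta(I,I')$ over the coarse pairs of $\mathcal D_\nu$ and over those fine pairs for which $\operatorname{dist}(I,E)\le\nu\max(\lambda,|I|)$.

**Lemma 6.1.** *If the constant $\nu$ is large enough in terms of $\nu_0$ and $\ell$, then, uniformly in $\lambda$ and $E$,*

$$|\mathcal H_n(Su,u,\dots,u)|\lessapprox\mathsf b\,c_E^2\,\lambda^{-1}d(E)+\|u_{\tilde E}\|_{L^2}^2\|u_{\tilde E}\|_\varpi^2 .\tag{6.2}$$

*If $b=1$ and $S=i\Gamma(D)$, the last term can be omitted.*

*Proof.* Write $u_J^+=u_J$ and $u_J^-=\overline{u_J}$. A *block* at scale $\Lambda$ is a list $u_j=u_{J_j}^\pm$, $1\le j\le n$, where the $J_j\subset[0,3N]$ are dyadic intervals of length $\Lambda$. Its *value* is $\mathcal H_n(Su_1,u_2,\dots,u_n)$. Its *hull* $H$ is the smallest closed interval containing all the $J_j$. We call the block

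- *near* if $|H|\le D_0\Lambda$;
- *balanced* if it has equally many signs of each kind;
- *paired* if there are four distinct indices forming two pairs, each consisting of intervals at distance at least $\Lambda$.

If a block is not paired, then all but one of its intervals lie in an interval of length $2\Lambda$. To see this, order the intervals, and try to pair the first with the second last and the second with the last. It follows that

$$\text{in a balanced block that is neither near nor paired, the frequencies satisfy }\Big|\sum\xi_j\Big|\ge2\Lambda .\tag{6.3}$$

**1. Paired blocks.** If $\hat g$ is supported in an interval of length at most $1$, then $|g|^2\lesssim\langle\cdot\rangle^{-2}*|g|^2$. Hence

$$\|f\,g(\cdot+h)\|_{L^2}^2\lesssim\langle h\rangle\,\mathcal B(f,g).$$

In a paired block, apply this to the two pairs $(J,J')$ and $(J'',J''')$, and bound the other factors in $L^\infty$. If the value is nonzero, then $J_1$ meets $E$ and some other $J_j$ reaches $(\inf E-2)/n$. Therefore $\prod c_{J_j}\lesssim c_E^2$. By (3.2) and (d),

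$$|\text{value}|\lessapprox\mathsf b\,c_E^2\big(\beta(J,J')+\beta(J'',J''')\big).\tag{6.4}$$

**2. Scales $\Lambda\ge\lambda$.** Expand the left side of (6.2) into blocks at scale $\ell$. Call a block *low* if all its intervals lie in $[0,Q_0\ell]$. In the first alternative of (b), low blocks have value zero and we discard them. In the second, we keep them for Step 3.

Consider a block with nonzero value that is neither low nor paired. The frequencies of its arguments sum to zero, and all but one have modulus within $2\ell$ of some $k$. Since the block is not low, $k\ge Q_0\ell/(2n)$. Thus $2\ell\le\theta_0k$ if $Q_0$ is large. The symbol vanishes at harmonic points, so the signs of these $n-1$ frequencies sum to $\pm1$. The last frequency then has modulus within $2n\ell$ of $k$, and the block is near.

Hence the nonzero blocks that are neither low nor near are paired. They are bounded by (6.4) after subdivision into coarse pairs. Also, a near block that is not low has value zero unless it is balanced.

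Split each balanced near block into its $2^n$ children at half the scale. Set aside the children that are not near, and repeat with the others. A block set aside at scale $\Lambda$ has $|H|\le2D_0\Lambda$. If $\Lambda\ge\lambda$ and its value is nonzero, then it is paired, by (6.3). It also lies within $O(\Lambda)$ of the good point in $E$. Its two pairs are therefore fine when $\Lambda<\nu^{-3}$, and otherwise they are bounded unions of coarse pairs. By (6.4), all these blocks are accounted for by the first term in (6.2).

**3. Symmetrization.** At scale $\lambda$ we are left with low blocks and balanced near blocks. Discard those in which no interval meets $E$. The rest form a permutation-invariant family of $O(1)$ blocks contained in $\tilde E$.

In each of these, replace $S$ by $ib\Gamma(D)$, and then replace $b(x+h_1)$ by $b(x)$ in (3.2). To bound the errors, use (6.1) and (2.3) on two factors. On the remaining factors, of which there are at least two, use

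$$\|u_J\|_{L^\infty}\lesssim|J|^{1/2}\|u_J\|_{L^2}.\tag{6.5}$$

The translations cost at most $\langle h\rangle^{2-\gamma}$, as permitted by (3.2). The errors are thus bounded by the last term in (6.2).

By the symmetry of $\mu$, it remains to sum over the family the quantities

$$X(\Gamma)=\iint b(x)\mu(h)\sum_j(i\Gamma(D)u_j)(x+h_j)\prod_{l\ne j}u_l(x+h_l)\,dh\,dx .$$

Conservation of action and of momentum take the form

$$X(\operatorname{sgn}\xi)=0\ \text{ for balanced blocks},\qquad X(\xi)=-\iint b'(x)\mu(h)\prod_ju_j(x+h_j)\,dh\,dx .\tag{6.6}$$

On a low block, $\Gamma$ is a multiple of $\xi$ with slope at most $1/\lambda$. By (6.5) and (6.6), such a block is bounded by the last term in (6.2).

**4. Scales $\Lambda<\lambda$.** Continue splitting the near blocks, now using the multilinear quantity $X(\Gamma)$. By (6.5), the total contribution of the near blocks at scale $\Lambda$ tends to zero as $\Lambda\to0$. It suffices to consider a block set aside at scale $\Lambda$.

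If $H$ contains no good point, then on $\pm H$ we have $\Gamma=\alpha_0\operatorname{sgn}\xi+\alpha_1\xi$ with $|\alpha_1|\le1/\lambda$. By (6.5) and (6.6),

$$|X(\Gamma)|\lessapprox\frac\Lambda\lambda\|u_H\|_{L^2}^2\|u_{\tilde E}\|_\varpi^2 .\tag{6.7}$$

If $H$ contains a good point $\xi_0$, use (6.6) to replace $\Gamma$ by $\Gamma-\Gamma(\xi_0)\operatorname{sgn}\xi$. This multiplier has $BV$ norm $O(\Lambda/\lambda)$ on $\pm H$. There are two cases.

- If the block is paired, we obtain (6.4) with an extra factor $\Lambda/\lambda$. Its pairs are fine or are bounded unions of coarse pairs, so it is accounted for by $\lambda^{-1}d(E)$.
- If it is not paired, (6.3) allows us to replace $b$ by a smooth projection of $b$ to frequencies of size comparable to $\Lambda$. This projection is $O(\varpi/\Lambda)$ by (2.3), and we obtain (6.7) again.

At each scale the hulls have bounded overlap. Hence the terms (6.7) sum geometrically to the last term in (6.2). When $b=1$ and $S=i\Gamma(D)$, every contribution that we bounded by this term is zero. ∎

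## 7. Convex hull estimate

Fix constants $0<k_1<1/4$ and $\nu_1\ge1$. For an integer $0\le k\le\nu_1N$, let

$$U=[k-1,k+2]\cap[k_1,\infty),\qquad U'=\{\xi\in U:\operatorname{dist}(\xi,\partial U)\ge k_1\}.$$

Define $W(\xi,t)$ and $Y(\xi,t)$ on $U$ by

$$W''=\frac{k+1}{c(k)^2}\,\frac{|\hat u|^2}{\xi},\qquad Y=\frac{\xi^2}2-\frac W{\nu_1\varepsilon},$$

with $W=W'=0$ at the left endpoint. Primes denote $\xi$-derivatives. Let $Z(\cdot,t)$ be the largest convex minorant of $Y(\cdot,t)$ on $U$, and let $\mathcal C(t)=\{Z=Y\}$ be the contact set. We denote by $\mathcal C'$ the set of contact points at distance at least $k_1/2$ from $\partial U$.

**Lemma 7.1.** *There is a constant $\nu_0$, depending on $k_1$ and $\nu_1$, such that the following hold uniformly in $k$.*

*(i) $Z''$ is supported in $\mathcal C$, and*
$$0\le Z''\le1,\qquad 0\le Y-Z\lessapprox\varepsilon^2,\qquad |Z-\xi^2/2|\lessapprox\varepsilon .$$

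*(ii) Every point of $\mathcal C'$ is $\nu_0$-good.*

*(iii) There is a constant $C_2=C_2(k_1,\sigma)$ with the following property. If $\xi_0\in U$ is $\nu$-good and $\nu_1\ge2C_2\nu$, then $Z-\xi^2/2$ differs from an affine function by at most $C_2(\nu/\nu_1)(\xi-\xi_0)^2$.*

*(iv) $Z$ is Lipschitz in time. For every sufficiently large constant $\nu'$ and almost every $t$, the derivative $\partial_tZ$ agrees almost everywhere on $U'$ with an affine function plus a function $\Phi$ satisfying*

$$\|\Phi\|_{BV(U')}\lessapprox\varepsilon^{-1}\big(\mathcal D_{\nu'}(t)+R^{-1}\big).$$

*Proof.* Let $\mathsf m=\int_UW''$, so that $\mathsf m\lessapprox\varepsilon^2$.

(i) On a component of $U\setminus\mathcal C$ of length $d$, the function $Z$ is the chord of $Y$. The chord of $W$ exceeds $W$ by at most $d\mathsf m/4$. At the midpoint, therefore,

$$0\le Y-Z\le-\frac{d^2}8+\frac{d\,\mathsf m}{4\nu_1\varepsilon}.$$

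Thus $d\lessapprox\varepsilon$, and $Y-Z\le d\mathsf m/(4\nu_1\varepsilon)\lessapprox\varepsilon^2$ on the component. The last bound in (i) follows from $|W|\lesssim\mathsf m$.

At an interior contact point, the symmetric second difference of $Z$ with step $\varrho$ is at most that of $Y$, and hence at most $\varrho^2$. Near any other point, $Z$ is affine. So $Z-\xi^2/2$ is concave, and $Z''\le1$.

(ii) At $\xi_0\in\mathcal C'$ the symmetric second differences of $Y$ are nonnegative. This says that

$$\int(\varrho-|\xi-\xi_0|)_+W''\,d\xi\le\nu_1\varepsilon\varrho^2\qquad(\varrho\le k_1/2).$$

It gives (5.3) for radii up to $k_1/4$. For larger radii, (5.3) follows from $\|u\|_{H^\sigma}\lessapprox\varepsilon$.

(iii) By (5.3) and the bound on $\mathsf m$, the function $W$ exceeds its tangent line at $\xi_0$ by at most $C_2\nu\varepsilon(\xi-\xi_0)^2$. After subtracting an affine function, $Y$ therefore lies between

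$$\big(\tfrac12-C_2\nu/\nu_1\big)(\xi-\xi_0)^2\quad\text{and}\quad\tfrac12(\xi-\xi_0)^2 .$$

The lower function is convex, so $Z$ satisfies the same bounds.

(iv) Taking the convex minorant is a contraction in the uniform norm, so $Z$ is Lipschitz in time. Fix $t$ and $\xi\in U'$. By the proof of (i), we can write $\xi=\tau\xi_1+(1-\tau)\xi_2$, with $\xi_1,\xi_2\in\mathcal C'$ consecutive or equal, in such a way that

$$Z(\xi,t')\le\tau Y(\xi_1,t')+(1-\tau)Y(\xi_2,t')$$

for all $t'$, with equality at $t'=t$. Wherever $\partial_tZ$ exists, it is therefore the linear interpolant of $\partial_tY|_{\mathcal C'}$.

Let $\xi_\pm$ be the extreme points of $\mathcal C'$. Subtracting from $\partial_tY$ its affine interpolant at $\xi_\pm$ leaves

$$\Phi_0(\xi)=\frac1{\nu_1\varepsilon}\int\mathsf G(\xi,\eta)\,\partial_tW''(\eta)\,d\eta ,$$

where $\mathsf G$ is the Dirichlet Green's function of $-\partial_\xi^2$ on $[\xi_-,\xi_+]$. It suffices to bound the variation of $\Phi_0$ over $\mathcal C'$.

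For increasing points $\xi_j\in\mathcal C'$ and any choice of signs, let

$$\Gamma(\eta)=\sum_j\pm\big(\mathsf G(\xi_{j+1},\eta)-\mathsf G(\xi_j,\eta)\big).$$

This function is piecewise linear, its corners lie in $\mathcal C'$, and $|\Gamma'|\le2$. Extend it by zero on $(0,\infty)$ and then as an odd function. By (3.5),

$$\int_0^\infty\frac\Gamma\xi\,\partial_t|\hat u|^2d\xi=-\sum_nn\,\mathcal H_n(i\Gamma(D)u,u,\dots,u)+O(c(k)^2R^{-2}).$$

Apply Lemma 6.1 with $b=1$, $E=[\xi_-,\xi_+]$, and a dyadic constant $\lambda=\ell\le k_1/Q_0$, enlarging $\nu_0$ if necessary. The right side is $\lessapprox c(k)^2(\mathcal D_{\nu'}+R^{-1})$, which proves (iv). ∎

*Proof of Lemma 5.4, assuming Lemma 5.3.* Take $\nu_1=1$ and $k_1=\min(\delta/2,1/8)$. Put $\tilde\phi=\xi\phi/(k+1)$, which is supported in $U'$. Then

$$c(k)^{-2}\int\phi|\hat u|^2=\int\tilde\phi\,W''=\varepsilon\int\tilde\phi-\varepsilon\int\tilde\phi''\,Y .$$

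By Lemma 7.1(i), replacing $Y$ by $Z$ makes an error $\lessapprox\varepsilon^3\|\phi\|_{C^2}$. By Lemma 7.1(iv) and Lemma 5.3, the quantity $\varepsilon\int\tilde\phi''Z$ changes by $\lessapprox\varepsilon^4\|\phi\|_{C^2}$ over $[0,T_1]$. ∎

## 8. Interaction Morawetz estimate

We will prove that for every constant $\nu$ there is a constant $\nu'$ such that

$$\int_0^{T_1}\mathcal D_\nu\,dt\lessapprox\varepsilon^4+\varepsilon^{2/3}\int_0^{T_1}\mathcal D_{\nu'}\,dt .\tag{8.1}$$

This implies Lemma 5.3. For small $\varepsilon$, the coefficient of the last integral, including the implicit factor, is at most $\varepsilon^{1/2}$. We apply (8.1) $2M$ times and then use (5.4). The final remainder is $\lessapprox\varepsilon^MT\varepsilon^4=\varepsilon^4$.

### 8.1. Frequency bands

Let $Q$ be a large power of $2$ depending only on $\gamma$ and $n_*$. Call one of the pairs $(I,I')$ of Section 5 *eligible* if it is coarse, or if

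$$R^{-1}\le|I|<\nu^{-3},\qquad I\subset[1/(2\nu),\infty),\qquad\operatorname{dist}(I,I')\le2\nu|I| .$$

This condition does not depend on time. Every pair in $\mathcal D_\nu(t)$ is eligible unless $|I|<1/R$, and those pairs contribute $\lessapprox R^{-1}$.

Split the two intervals of each eligible pair into *bands* $A=[\xi_A,\xi_A+\lambda)$, where $\lambda=|I|/Q^2$. If $I$ starts at $0$, merge its first $Q$ bands into the *lowest band* $[0,k_0)$, where $k_0=\nu^{-3}/Q$. We call the other bands *ordinary*.

Let $\mathcal P$ be the set of all resulting pairs $(A,B)$, with $A\subset I$ and $B\subset I'$. There are $O(\log R)$ values of $\lambda$. Each band belongs to $O(N)$ pairs, and $\#\mathcal P\lessapprox R$.

We use Section 7 with $k_1=k_0/4$ and a constant $\nu_1\ge\nu$ chosen below. To a band $A$ we attach the function $Z$ with index $k=\lfloor\inf A\rfloor$.

### 8.2. Cutoffs adapted to the solution

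For $\xi_1<\xi_2<\xi_3$, define the nonnegative tent function

$$\mathsf h(\xi)=\lambda^{-2}\big[(\xi_3-\xi_2)(\xi-\xi_1)_+-(\xi_3-\xi_1)(\xi-\xi_2)_++(\xi_2-\xi_1)(\xi-\xi_3)_+\big].$$

For an ordinary band, let $A^*=\xi_A+[-3\lambda,5\lambda]$. Take smooth probability densities $\phi_1,\phi_2,\phi_3$ at scale $\lambda$, supported respectively in

$$\xi_A+[-2\lambda,-\lambda],\qquad \xi_A+[\lambda,2\lambda],\qquad \xi_A+[3\lambda,4\lambda].$$

Set

$$\Gamma_A(\xi,t)=\iiint\mathsf h(\xi)\prod_{j=1}^3\phi_j(\xi_j)Z''(\xi_j,t)\,d\xi_j .$$

For the lowest band, let $A^*=[0,5k_0]$. In this case we fix $\xi_1=0$ and integrate only in $\xi_2$ and $\xi_3$, with densities supported in $[k_0,2k_0]$ and $[3k_0,4k_0]$.

By Lemma 7.1(i) and (ii), $\Gamma_A$ is nonnegative and satisfies $|\partial_\xi^j\Gamma_A|\lesssim\lambda^{-j}$ for $\xi>0$ and $j\le2$. It is affine on every interval in $(0,\infty)$ that contains no $\nu_0$-good point. Moreover, almost everywhere,

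$$|\partial_t\Gamma_A|\lesssim\lambda^{-2}\operatorname{osc}_{A^*\cap U'}\Phi .\tag{8.2}$$

Indeed, when $\partial_t$ falls on $Z''(\xi_j)$, we integrate by parts twice. The measure $\partial_{\xi_j}^2(\mathsf h\phi_j)$ has mass $O(\lambda^{-2})$ and annihilates affine functions.

Choose a smooth cutoff $0\le\chi_A\le1$ at scale $\lambda$, supported in $A^*$ and equal to $1$ near the supports of all the tents. With $\vartheta=\varepsilon^{1/3}$, define

$$m_A=\big(\Gamma_A/\xi+\vartheta^2\chi_A^2\big)^{1/2}.$$

Extend $m_A$ and $\chi_A$ to $\xi<0$ by zero for an ordinary band, and evenly for the lowest band. A nonnegative function $w$ on $\mathbb R$ satisfies $|w'|^2\le2\|w''\|_{L^\infty}w$. Applying this to $\Gamma_A/\xi$ gives

$$|m_A|+\lambda|m_A'|\lesssim1,\qquad|m_A''|\lesssim\vartheta^{-1}\lambda^{-2},\qquad\|\partial_tm_A\|_{L^\infty}\lesssim\vartheta^{-1}\|\partial_t\Gamma_A\|_{L^\infty}.\tag{8.3}$$

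The density associated with $A$ is

$$\rho_A=|f_A|^2-\vartheta^2|g_A|^2,\qquad f_A=m_A(D)u,\qquad g_A=\chi_A(D)u .$$

Call $A$ *active* at time $t$ if $A^*\cap U'$ meets $\mathcal C(t)$. If $A$ is not active, then $\Gamma_A=0$ and $\rho_A=0$ at all nearby times. If $A$ is active, then Lemma 7.1(ii) gives

$$\|u_J\|_{L^2}^2\lesssim\varepsilon\lambda\,c_A^2\quad\text{for every interval $J$ contained in an $O(\lambda)$-neighborhood of }A.\tag{8.4}$$

Suppose now that $(I,I')$ is eligible and occurs in $\mathcal D_\nu(t)$. We claim that $\int\phi_jZ''\ge1/2$ for each of its bands. We have

$$\int\phi_j(Z''-1)=\int\phi_j''\,(Z-\xi^2/2).$$

For a coarse pair this is $\lessapprox\varepsilon$, by Lemma 7.1(i). For a fine pair, Lemma 7.1(iii) bounds it by $CC_2(\nu/\nu_1)(\nu Q^2)^2$, with $C$ independent of $\nu_1$. We fix $\nu_1$ large enough to prove the claim.

The bands of $(I,I')$ are therefore active, and $m_A\gtrsim N^{-1/2}$ on $A$. Applying Lemma 2.1(i) to $\mathbf 1_A/m_A$ and summing, we obtain

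$$\mathcal D_\nu(t)\lessapprox R^{-1}+\sum_{\text{active}}\lambda\,\frac{\mathcal B(f_A,f_B)}{c_A^2c_B^2}.\tag{8.5}$$

Here and below, the sum is over the pairs in $\mathcal P$ whose two bands are active.

We also need a converse bound. Let $A^{**}$ be the $(Q^2\lambda/4)$-neighborhood of $A$ in $[0,\infty)$. If $\nu'$ is large, then

$$\sum_{\text{active}}\lambda\,\beta(A^{**},B^{**})\lessapprox\mathcal D_{\nu'}(t).\tag{8.6}$$

To prove this, cover $A^{**}$ and $B^{**}$ by dyadic intervals of length $\min(\lambda,\nu'^{-3})$. If $\lambda\ge\nu'^{-3}$, the resulting pairs are coarse for $\nu'$. Otherwise they lie within $O(\lambda)$ of a $\nu_0$-good point, so they are fine for $\nu'$.

### 8.3. The interaction functional

Define

$$\mathcal Q(t)=\sum_{(A,B)\in\mathcal P}\frac1{c_A^2c_B^2}\iint a(x-y)\rho_A(x)\rho_B(y)\,dx\,dy .$$

This function is Lipschitz in time. By (2.2) and the bounded overlap of the $A^*$ at each scale, $|\mathcal Q|\lessapprox\varepsilon^4$. Only active pairs contribute to $\mathcal Q'$, which we divide into four parts.

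**Linear terms.** Let $f\in\{f_A,g_A\}$ and $g\in\{f_B,g_B\}$. Along the linear flow, the derivative of $\iint a(x-y)|f(x)|^2|g(y)|^2$ is

$$\int P_y(f)|g(y)|^2dy-\int P_x(g)|f(x)|^2dx .$$

By Lemma 2.2, this equals $V\mathcal B(f,g)+O(R^{-1/2}\|f\|_{L^2}^2\|g\|_{L^2}^2)$ for a number $V$ that we now estimate.

If $A$ is ordinary, then

$$V=2\log(\xi_B/\xi_A)+O(\lambda/\xi_A),$$

with a constant depending only on $\gamma$. Since $\xi_B-\xi_A\ge Q^2\lambda$ and $\xi_A\ge Q\lambda$, the first term is at least $Q\lambda/\xi_A$. If $A$ is the lowest band, then $\xi_B\ge Qk_0$, and

$$2\log Q-C\le V\lesssim\log R,$$

where $C$ depends only on $\gamma$. For large $Q$, both cases give $\lambda/N\lesssim V\lessapprox\lambda$.

The terms with $(f,g)=(f_A,f_B)$ thus control $\mathcal D_\nu$, by (8.5). The other terms carry a factor $\vartheta^2$. By (8.3), Lemma 2.1(i) and (8.6), their sum is $\lessapprox\vartheta^2\mathcal D_{\nu'}$. The errors sum to $\lessapprox R^{-1/2}$.

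**Nonlinear terms.** Consider the nonlinear part of $\int b\,\partial_t\rho_A$, where $b=a*\rho_B$. The term with $A$ and $B$ exchanged is treated in the same way. This part equals

$$-2\sum_nn\,\mathcal H_n(Su,u,\dots,u),\qquad Su=\partial_x\operatorname{Re}\big[m_A(D)\,b\,m_A(D)u-\vartheta^2\chi_A(D)\,b\,\chi_A(D)u\big],$$

where $S$ is extended complex-linearly from real functions.

We have $\xi(m_A^2-\vartheta^2\chi_A^2)=\Gamma_A$. Moving $b$ to the left therefore turns $S$ into a constant multiple of $ib\Gamma_A(D)$, with $\Gamma_A$ extended oddly. Lemma 2.1(ii) and (8.3) bound the commutators. After division of $S$ by a constant, the hypotheses of Section 6 hold with

$$E=A^*,\qquad\mathsf b\lessapprox\|u_{B^*}\|_{L^2}^2,\qquad\varpi=CN\vartheta^{-1}K*(|f_B|^2+|g_B|^2).$$

The two scales in that section are chosen as follows, and $\nu_0$ is enlarged if necessary.

- If the band defining $b$ is ordinary, we use $8\lambda$ and $\ell=8k_0/Q$. The second alternative in (b) applies when $E$ belongs to the lowest band, and the first applies otherwise.
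- If the band defining $b$ is the lowest one, we take both scales equal to $16k_0$. Then $E\subset[Qk_0,\infty)$, so the first alternative applies.

For large $Q$, these choices also give $\tilde E\subset A^{**}$. By Lemma 6.1 and (8.4), the contribution of the pair to $\mathcal Q'$ is

$$\lessapprox\varepsilon\,d(A^*)+\varepsilon\vartheta^{-1}\lambda\,\beta(A^{**},B^{**}),$$

where $d$ is formed from $\mathcal D_{\nu'}$.

For fixed $\lambda$, a coarse pair occurs in $d(A^*)$ for $O(N/\lambda)$ bands. A fine pair $(I,I')$ occurs for $O(\max(1,|I|/\lambda))$ bands. Hence $\sum_Ad(A^*)\lessapprox\mathcal D_{\nu'}$. Together with (8.6), this bounds the nonlinear terms by $\lessapprox\varepsilon\vartheta^{-1}\mathcal D_{\nu'}$.

**Motion of the cutoffs.** The term containing $\partial_tm_A$ is bounded by

$$\frac{CN}{c_A^2c_B^2}\,\|\partial_tm_A\|_{L^\infty}\|u_{A^*}\|_{L^2}^2\|u_{B^*}\|_{L^2}^2\lessapprox\varepsilon^2\vartheta^{-1}\operatorname{osc}_{A^*\cap U'}\Phi ,$$

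by (8.2)–(8.4). For each $k$ and $\lambda$, the oscillations sum to $O(\|\Phi\|_{BV})$. By Lemma 7.1(iv), these terms and the corresponding terms for $B$ contribute $\lessapprox\varepsilon\vartheta^{-1}(\mathcal D_{\nu'}+R^{-1})$.

**The remainder.** The term $r$ in (3.5) contributes $\lessapprox R^{-2}\,\#\mathcal P\lessapprox R^{-1}$.

Since $\vartheta^2=\varepsilon\vartheta^{-1}=\varepsilon^{2/3}$, the four estimates give, for almost every $t$,

$$\mathcal Q'(t)\ge C^{-1}N^{-p}\,\mathcal D_\nu(t)-CN^p\big(\varepsilon^{2/3}\mathcal D_{\nu'}(t)+R^{-1/2}\big),$$

with $p$ depending only on $M$. Integrate this inequality, using $|\mathcal Q|\lessapprox\varepsilon^4$ and $TR^{-1/2}=\varepsilon^{10}$. This proves (8.1), and hence Lemma 5.3 and Theorem 5.1. ∎
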